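\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref,enumerate}
\title[Random walks on minimal spanning forests]{Recurrence and spectral dimension of random walks on minimal spanning forests in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\N{\mathcal{N}}
\def\F{\mathcal{F}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\d{\,\mathrm{d}}
\def\e{\varepsilon}
\def\DT{\operatorname{DT}}
\def\Gab{\operatorname{Gab}}
\def\MSF{\operatorname{MSF}}
\def\Vol{\operatorname{Vol}}
\def\capa{\operatorname{cap}}
\def\Reff{R_{\mathrm{eff}}}

\newtheorem*{ass*}{Assumptions}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{crit}[theo]{Criterion}
\newtheorem{rem}[theo]{Remark}
\newenvironment{dem}{\vskip 2mm\noindent{\it Proof}:}{\hfill$\square$\vskip 2mm}

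\begin{document}
\begin{abstract}
We study random walks on the trees of the Euclidean minimal spanning forest of a Poisson point process in $\RR^d$, and on the subgraphs of the Gabriel graph and of the Delaunay triangulation induced by these trees. For large $d$ we prove that, almost surely, all these walks are recurrent and have spectral dimension $3/2$. In $n$ steps they travel a distance $n^{1/4+o(1)}$ along the tree and $n^{1/8+o(1)}$ in space. For the trees themselves, we obtain the same exponents on $\ZZ^d$ when $d\geq 11$ and on spread-out lattices in every dimension $d\geq 7$. The proofs combine a resistance criterion with an analysis of invasion percolation through the capacity of the invaded set.
\end{abstract}
\maketitle

{\bf Key words:} Random walk in random environment; minimal spanning forest; spectral dimension; invasion percolation; Delaunay triangulation; Gabriel graph; Poisson point process.

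{\bf AMS 2020 Subject Classification:} Primary: 60K37, 60D05; secondary: 60K35, 05C81.

\section{Introduction and main results}
A Poisson point process in $\RR^d$ carries three nested graphs: its minimal spanning forest, its Gabriel graph and its Delaunay triangulation. On the two larger ones, random walks behave as they do on $\ZZ^d$. Rousselle \cite{R1} proved that they are recurrent for $d=2$ and transient for $d\geq3$, and then obtained a quenched invariance principle on the triangulation \cite{R2}. The forest is of a different nature. Its long paths run through nearly critical percolation clusters, so a walk on one of its trees should be subdiffusive.

The exponents of such walks are known in high dimensions for critical percolation clusters \cite{KN} and for uniform spanning forests \cite{Hu1}; in both cases the spectral dimension is $4/3$. For minimal spanning forests they have been computed in the mean-field model, which has no ambient geometry. Addario-Berry \cite{AB} showed that the local limit of the minimal spanning tree of the complete graph has cubic volume growth (see also \cite{Mak}), and Nachmias and Tang \cite{NT} proved that its spectral dimension is $3/2$. Jackson and Read \cite{JR} argued, non-rigorously, that the mean-field picture is valid for $d>6$. In finite dimensions the branching structure behind these computations is lost, and the forest has only very recently been shown to be disconnected in high dimensions \cite{Disc}.

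In this paper we determine the exponents of the walk in finite dimensions, using only standard mean-field bounds for percolation. We also show that, for large $d$, they are unchanged when the walk may use every Delaunay edge joining two points of its tree.

\subsection{Models and conditions}\label{models}
We treat two weighted graphs in parallel. The vertex set is denoted by $V$.
\begin{itemize}
\item In the \emph{Poisson model}, $\N$ is a Poisson point process of unit intensity in $\RR^d$, and any two vertices are joined by an edge whose weight is its Euclidean length. In the proofs we take $V=\N\cup\{0\}$.
\item In the \emph{lattice model}, $V=\ZZ^d$ and the weights are independent and uniform on $[0,1]$. The edges are the pairs with $\Vert x-y\Vert_1=1$ (nearest-neighbor lattice) or with $0<\Vert x-y\Vert_\infty\leq L_0$ (spread-out lattice of range $L_0$).
\end{itemize}
Paths are always self-avoiding, and their length is their number of edges. A path is \emph{$p$-open} if its weights are at most $p$. Let $\theta(p)$ be the probability that an infinite $p$-open path starts at $0$, and let $p_c=\inf\{p:\theta(p)>0\}$. Let $\tau_p(x)$ be the probability that a $p$-open path joins $0$ to $x$, the point $x$ being added to $V$ in the Poisson model. On the lattice, integrals stand for sums and $\Vol$ for cardinality. Put $G(x)=(1+|x|)^{2-d}$.

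\begin{ass*}
There are constants $c,C,\e_0>0$ such that, for all $x$ and all $0<\e\leq\e_0$:
\begin{itemize}
\item[{\bf (T)}] $\tau_{p_c}(x)\leq CG(x)$;
\item[{\bf (S)}] $\int(1+\e|x|^2)\,\tau_{p_c-\e}(x)\d x\leq C/\e$;
\item[{\bf (P)}] $c\e\leq\theta(p_c+\e)\leq C\e$.
\end{itemize}
\end{ass*}
These bounds are known in high dimensions, as we recall in Section \ref{examples}. We take $\e_0$ small enough in terms of the model; in particular $\e_0\leq\min(1,p_c/20)$.

\subsection{The graphs}
\begin{description}
\item[The forest] An edge belongs to the minimal spanning forest $\MSF$ if its endpoints are not joined by a path of strictly lighter edges \cite{AS,Al1,LPS}. Since {\bf (P)} gives $\theta(p_c)=0$, Alexander's results \cite{Al1,Al2} show that, almost surely, every tree of $\MSF$ is infinite and has one end. Thus exactly one infinite path of $\MSF$ starts at each vertex $x$; we call it the \emph{ray} of $x$. The \emph{past} of $u$ is the set of vertices whose ray contains $u$. We write $T(x)$ for the tree containing $x$ and $d_T$ for its graph distance.
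\item[The invasion tree] Set $v_0=x$ and $A_i=\{v_0,\dots,v_i\}$, with $A_{-1}=\emptyset$. The lightest edge leaving $A_i$ has weight $w_{i+1}$ and outer endpoint $v_{i+1}$. These edges form a subtree $I(x)$ of $T(x)$, rooted at $x$. The words ancestor, descendant and depth refer to this rooted tree.
\item[Enlargements] An \emph{enlargement} of $T=T(x)$ is a graph with the same vertices which contains $T$ and in which, for each $\eta>0$, only finitely many edges $\{y,z\}$ satisfy $|y-z|>\min(|y|,|z|)^\eta$. In the Poisson model, the subgraphs $\Gab[T]$ and $\DT[T]$ of the Gabriel graph and of the Delaunay triangulation induced by the vertices of $T$ are enlargements (see Subsection \ref{tools}).
\end{description}

\subsection{The random walks}
Let $H$ be one of these graphs. Give its edges conductances $\mathsf C(y,z)$ lying between two positive constants, and set $\mathsf m(y)=\sum_z\mathsf C(y,z)$. Under $P_x$, the walk $(X_n)$ starts at $x$ and jumps from $y$ to $z$ with probability $\mathsf C(y,z)/\mathsf m(y)$. We consider the statements
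\begin{equation}\label{return}
P_x[X_{2n}=x]=n^{-3/4+o(1)}
\end{equation}
and
\begin{equation}\label{displ}
\frac{\log d_T(x,X_n)}{\log n}\longrightarrow\frac14,\qquad
\frac{\log|X_n-x|}{\log n}\longrightarrow\frac18\qquad\text{in $P_x$-probability.}
\end{equation}
The first one says that the spectral dimension is $3/2$.

\subsection{Main results}
\begin{theo}\label{main}\
\begin{enumerate}
\item There is $d_0$ such that the following holds for $d\geq d_0$, for almost every realization of $\N$ and for every $x\in\N$. The random walks on $T(x)$, $\Gab[T(x)]$ and $\DT[T(x)]$ are recurrent and satisfy \eqref{return} and \eqref{displ}.
\item Consider the nearest-neighbor lattice with $d\geq11$, or a spread-out lattice with $d\geq7$ and sufficiently large range. Almost surely, for every $x$, the random walk on $T(x)$ satisfies \eqref{return} and \eqref{displ}.
\end{enumerate}
\end{theo}

To our knowledge, this is the first determination of the spectral dimension of a minimal spanning forest in a space of finite dimension $d\geq2$. Part (2) covers all the dimensions in which \cite{JR} predicts mean-field behavior.

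Recurrence is automatic for a one-ended tree, but not for its enlargements. By part (1), the forest cuts the Delaunay triangulation, which is transient, into recurrent induced subgraphs. The analogous question for uniform spanning forests was studied by Lyons, Peres and Sun \cite{LPSun} and by Li, Liu and Peres \cite{LLP}. Wilson's algorithm and Kirchhoff's formula, which are available in that setting, have no counterpart here.

Theorem \ref{main} is a consequence of the following more general result.

\begin{theo}\label{general}
Let $d\geq7$ and assume {\bf (T)}, {\bf (S)} and {\bf (P)}. Almost surely, the following holds for every vertex $x$.
\begin{enumerate}
\item The ball $\{y:d_T(x,y)\leq r\}$ has $r^{3+o(1)}$ vertices, and the walk on $T(x)$ satisfies \eqref{return} and \eqref{displ}.
\item The walk on the invasion tree $I(x)$ satisfies $P_x[X_{2n}=x]=n^{-2/3+o(1)}$.
\item If $d\geq300$, the walk on any enlargement of $T(x)$ is recurrent and satisfies \eqref{return} and \eqref{displ}.
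\end{enumerate}
\end{theo}

Part (2) gives the Alexander--Orbach value $4/3$ for invasion percolation, which was obtained on regular trees in \cite{AGHS}.

\begin{rem}
The dimension $d_0$ comes from the lace expansion and is not explicit. We have not tried to lower the value $300$, or to replace the factors $n^{o(1)}$ by logarithms. The results of \cite{Disc} are not used, and we claim no priority for any intermediate estimate on the invasion which may also follow from that work.
\end{rem}

\subsection{Organization of the paper}
Section \ref{seccrit} reduces the problem to bounds on volumes and resistances. Section \ref{secperc} collects estimates on nearly critical paths. The central step is in Section \ref{secinv}, where we prove that $w_n\leq p_c+n^{-1/2+o(1)}$. A large capacity of the invaded set forces small weights, and small weights force a large capacity; alternating these two implications gives the exponent $1/2$. Section \ref{sectree} deduces the geometry of the trees, and Section \ref{secenl} treats enlargements. The assumptions are checked in Section \ref{examples}.

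\section{A criterion for the spectral dimension}\label{seccrit}
Let $H$ be an infinite, connected, locally finite network with a distinguished vertex $o$, and let $\Reff$ denote effective resistance (see \cite[Chapter 2]{LyP}). The next statement is a variant of the criteria of \cite{BJKS,KM}.

\begin{crit}\label{crit}
Let $a>0$. Assume that there are finite sets $D_r\ni o$, indexed by the powers of $2$, such that:
\begin{enumerate}
\item $\mathsf m(D_r)\leq r^{a+o(1)}$,
\item $\Reff(o,D_r^c)\geq r^{1-o(1)}$,
\item $\mathsf m(\{y:\Reff(o,y)\leq r\})\geq r^{a-o(1)}$.
\end{enumerate}
Then the walk is recurrent and $P_o[X_{2n}=o]=n^{-a/(a+1)+o(1)}$. Assume in addition that a function $f\geq0$ and a number $b>0$ satisfy:
\begin{enumerate}
\item[(4)] for each $\delta>0$ there is $c>0$ such that, for large $r$,
\[\mathsf m\big(\{y\in D_r:f(y)\notin[r^{b-\delta},r^{b+\delta}]\}\big)\leq r^{a-c}.\]
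\end{enumerate}
Then $\log f(X_n)/\log n\to b/(a+1)$ in probability.
\end{crit}
\begin{dem}
Recurrence follows from (2). Put $g_n(y)=\sum_{j\leq n}P_y[X_j=o]/\mathsf m(o)$. Separating the visits to $o$ made before and after hitting $y$ gives $g_n(o)\leq\Reff(o,y)+g_n(y)$. By reversibility, $\sum_y\mathsf m(y)g_n(y)=n+1$. Hence (3) yields $g_n(o)\leq r+nr^{-a+o(1)}$, and so $g_n(o)\leq n^{1/(a+1)+o(1)}$. Since $P_o[X_{2n}=o]$ is non-increasing, it is at most $n^{-a/(a+1)+o(1)}$.

Fix $\eta>0$ and take $r$ of order $n^{1/(a+1)+\eta}$. An excursion from $o$ leaves $D_r$ with probability $1/(\mathsf m(o)\Reff(o,D_r^c))$. The walk therefore leaves $D_r$ by time $n$ with probability at most $g_n(o)/\Reff(o,D_r^c)$, which tends to $0$. For any set $S$, reversibility and the Cauchy--Schwarz inequality give
\[P_o[X_n\in S]^2\leq \mathsf m(S)\,P_o[X_{2n}=o]/\mathsf m(o).\]
With $S=D_r$ this proves the lower bound on the return probability, as $\eta$ is arbitrary. If $S$ is the set in (4), the right-hand side tends to $0$ once $\eta$ is small in terms of $c$. This proves the last claim.
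\end{dem}

\section{Percolation estimates}\label{secperc}
In Sections \ref{secperc} to \ref{secenl}, $d\geq7$ and the three assumptions hold. Unless stated otherwise, the invasion starts at $0$. It suffices to prove Theorem \ref{general} for $x=0$, by stationarity and, in the Poisson model, by the Mecke formula \cite{LP}.

The numbers $\delta,\eta>0$ are small. The constants $c,C$ may depend on them, but a term $O(\delta)$ in an exponent is bounded by $\delta$ times a constant depending only on $d$. Large real numbers used as lengths or indices are rounded to integers.

Consider events $E_r$ indexed by a large parameter $r$, such as $n$, $\ell$ or $1/\e$. They are \emph{likely} if $\PP[E_r^c]=O(r^{-c})$ for some $c>0$, and \emph{overwhelming} if this holds for every $c>0$. By the Borel--Cantelli lemma, likely events almost surely hold eventually along any geometric sequence.

\subsection{Tools}\label{tools}
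\subsubsection*{Mass transport} If $F(x,y)\geq0$ is a translation-invariant function of two vertices and of the configuration, then $\EE\sum_yF(0,y)=\EE\sum_yF(y,0)$. Together with the Cauchy--Schwarz inequality, this shows that a property of the root which is overwhelming in $r$ holds overwhelmingly for all vertices of $B(0,r^k)$ at once, for any fixed $k$.

\subsubsection*{Local regularity} In the Poisson model it is overwhelming that every unit ball centered in $B(0,r^k)$ contains at most $r^\eta$ vertices, and that every open ball of diameter $r^\eta$ centered there contains at least one. An endpoint of a Delaunay edge of length $l$ lies on the boundary of an empty ball of diameter $l$, and $\MSF\subset\Gab\subset\DT$. So these graphs overwhelmingly have no edge longer than $r^\eta$ within polynomial distance of $0$. In particular $\Gab[T]$ and $\DT[T]$ are almost surely enlargements of $T$.

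\subsubsection*{Diagram bounds} Suppose that we count tuples of vertices which are joined, in a prescribed pattern, by open paths of prescribed types having disjoint interiors and no common edge. The expected number of tuples is at most the integral, over their positions, of the product of the probabilities of the individual connections. On the lattice this is the van den Berg--Kesten (BK) inequality \cite{BK,Rei}. In the Poisson model it follows from the Mecke formula and the BK inequality of \cite{vdB}. Infinite paths are included by approximation.

One may also require two vertices of the tuple to form an edge with weight in $(p_c,p_c+\e]$. The corresponding kernel has integral at most $C\e$; on the lattice we use here the independence of that weight from the others. Finally, in the Poisson model, a path which is allowed to have length zero adds a unit atom at the origin to its kernel.

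\subsubsection*{The unexplored part} On the lattice, let $\F_i$ record $v_0,\dots,v_i$ and the weights of all edges touching $A_{i-1}$. In the Poisson model, let $\F_i=\sigma(v_0,\dots,v_i)$ and
\[U_i=\bigcup_{j<k\leq i}B(v_j,w_k).\]

\begin{lemm}\label{fresh}
Given $\F_i$, the weighted graph induced on $V\setminus A_{i-1}$ can be realized as a subgraph of an independent copy of the model rooted at $v_i$. The same holds, with two roots, for $V\setminus(A_{i-1}\cup A'_{j-1})$ when a second invasion $(v'_j)$ is run for $j$ steps from a given point $y$, added to $V$ in the Poisson model.
\end{lemm}
\begin{dem}
On the lattice, the weights which have not been examined remain independent and uniform. In the Poisson model, points $x_1,\dots,x_i$ of $\N$ are the first invaded ones exactly when two conditions hold: they would be invaded in this order if no other point were present, and the corresponding set $U_i$ contains no other point. By the Mecke formula, the other points form a Poisson process on $U_i^c$. The argument is the same for two invasions.
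\end{dem}
Every path descending from $v_i$ lies in $V\setminus A_{i-1}$, so the diagram bounds apply to it conditionally on $\F_i$.

\subsection{Long paths in the invaded set}
The next lemma uses a change of measure on the explored region, as in the derivation of critical exponents in \cite{Hu2}.

\begin{lemm}\label{tilt}
Let $\e\leq\e_0$ and $n,L\geq1$. Let $E$ be the event that, for some $i\leq n$, a $(p_c+\e)$-open path of length $L$ starts at $v_i$ and lies in $A_n\setminus A_{i-1}$. Then
\[\PP[E]\leq Cn\exp(C\e^2n-c\e L).\]
\end{lemm}
\begin{dem}
Write $p=p_c+\e$. We define two laws $\PP_\pm$. In the Poisson model they have intensities $1\pm s$, where $(1-s)^{1/d}p=p_c-\e$. By the proof of Lemma \ref{fresh}, their densities on $\F_n$ are $Z_\pm=(1\pm s)^ne^{\mp s\Vol(U_n)}$. On the lattice, the weights have density $1\pm s$ on $[0,p]$ and $1\mp sp/(1-p)$ on $(p,1]$, where $(1-s)p=p_c-\e$. The densities $Z_\pm$ on $\F_{n+1}$ are then products over at most $Cn$ edges.

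In both cases $s\leq C\e$ and $Z_+Z_-\geq e^{-C\e^2n}$. Therefore
\[\PP[E]\leq e^{C\e^2n}\,\EE\big[(Z_+Z_-)^{1/2};E\big]\leq e^{C\e^2n}\,\PP_-[E]^{1/2}.\]
Under $\PP_-$, the $p$-open graph is, up to a dilation, a copy of the usual $(p_c-\e)$-open graph. Count the $k$-tuples of vertices met in order along the path. Lemma \ref{fresh}, which also holds under $\PP_-$, and {\bf (S)} give
\[\PP_-[E]\leq n\binom Lk^{-1}(C/\e)^k\leq n\Big(\frac{Ck}{\e L}\Big)^k.\]
It remains to take $k=\lfloor \e L/(eC)\rfloor$.
\end{dem}

\subsection{Near-critical paths}
A path of length $k\geq1$ is called \emph{near-critical} if it is $(p_c+\e_0/k)$-open; paths of length zero are near-critical too. Subpaths of near-critical paths are near-critical. Let $\sigma_\ell(x)$, respectively $\lambda_\ell(x)$, be the probability that $0$ and $x$ are joined by a near-critical path of length at most $\ell$, respectively at least $\ell$.

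\begin{lemm}\label{paths}
For $\ell\geq2$ and $\delta>0$:
\begin{enumerate}[\rm(a)]
\item $\sigma_\ell\leq C(\log\ell)\,G$, $\ \int\sigma_\ell\leq C\ell$ and $\int|x|^2\sigma_\ell(x)\d x\leq C\ell^2$;
\item $\sup\lambda_\ell\leq C\ell^{1-d/2+\delta}$;
\item it is overwhelming that no near-critical path of length at most $\ell$ starting at $0$ leaves $B(0,\ell^{1/2+\delta})$;
\item a near-critical path of length at least $\ell$ starts at $0$ with probability at most $C\ell^{-1+\delta}$.
\end{enumerate}
\end{lemm}
\begin{dem}
We use a thinning argument, as in \cite{Sa}. Let $p=p_c+\e_0/j$ and $q=p_c-\e_0/j$. On the lattice, keep each $p$-open edge with probability $q/p$. In the Poisson model, keep each point of $\N$ with probability $(q/p)^d$ and contract space by the factor $q/p$. This turns the $p$-open graph into a copy of the $q$-open graph, and a given path of length less than $2j$ survives with probability at least $c$. Hence the probability that a near-critical path of length in $[j,2j)$ joins $0$ to $x$ is at most $C$ times the probability that a $q$-open path of such a length joins $0$ to $x$, or to $qx/p$ in the Poisson model. Summing over dyadic $j$ and using {\bf (T)} and {\bf (S)} proves (a).

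(b) By the same summation, it suffices to bound the probability that a $p_c$-open path of length at least $\ell$ joins $0$ to $x$. Let $R=\ell^{1/2-\eta}$ and $D=B(0,R)\cup B(x,R)$. The probability that such a path has at least half of its interior vertices outside $D$ is at most
\[\frac C\ell\int_{D^c}G(y)G(x-y)\d y\leq \frac{C}{\ell}R^{4-d}=C\ell^{1-d/2+(d-4)\eta}.\]
If at least half of them are in $D$, we count $k$-tuples of these vertices. As $\int_DG(y-z)\d y\leq CR^2$ for all $z$, this case has probability at most $C_k(R^2/\ell)^k$ for every $k$.

(c) Let $R=\ell^{1/2+\delta}$ and $m_j=\min(\ell^{j\delta},\ell)$. We prove by induction on $j\leq\lceil1/\delta\rceil$ that, for every $b>0$, overwhelmingly no near-critical path from $0$ of length at most $m_j$ leaves $B(0,bR)$. This is clear for $j=0$.

Assume it for $j$, fix $b$ and $k$, and put $\rho=bR/(4k+4)$. Overwhelmingly, no near-critical path of length at most $m_j$ starting in $B(0,C\ell)$ moves by more than $\rho$. Suppose that this holds and that a near-critical path from $0$ of length at most $m_{j+1}$ leaves $B(0,bR)$. For $1\leq i\leq k$, consider its first vertex outside $B(0,4i\rho)$ and the next $m_j$ vertices. Choosing one vertex in each of these $k$ stretches gives at least $m_j^k$ tuples. Each is visited in order, with consecutive distances at least $\rho$, starting from $0$. By (a), this has probability at most
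\[m_j^{-k}\big(Cm_{j+1}^2/\rho^2\big)^k\leq C_{b,k}\,\ell^{-\delta k}.\]
Since $k$ is arbitrary, the induction is complete.

(d) By thinning, it suffices to consider $q$-open paths of length $\ell$, where $q=p_c-\e_0/\ell$. Let $n=\ell^{2-\delta}$. By {\bf (S)}, the $q$-open cluster of $0$ has more than $n$ vertices with probability at most $C\ell/n$. Otherwise it is contained in $A_n$, and we apply Lemma \ref{tilt} with $\e=n^{-1/2}$ and $L=\ell$.
\end{dem}

\section{The weights of the invaded edges}\label{secinv}
The convergence of $\sup_{i\geq n}w_i$ to $p_c$ goes back to \cite{CCN}. We need the following quantitative form.

\begin{prop}\label{level}
For every $\delta>0$, it is likely that $w_i\leq p_c+i^{-1/2+\delta}$ for all $i\geq n$. It is overwhelming that $w_i\leq p_c+i^{-3/10}$ for all $i\geq n$.
\end{prop}

For a finite set $A\subset\RR^d$, define
\[\capa(A)=\max_{\emptyset\neq S\subset A}\frac{|S|^2}{\sum_{x,y\in S}G(x-y)}.\]
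(Capacities also govern hitting probabilities of critical clusters; see \cite{ASS}.) There is a probability measure $\mu$ on $A$ such that
\begin{equation}\label{potential}
\sup_y\int G(y-a)\,\mu(\mathrm da)\leq C/\capa(A).
\end{equation}
Indeed, take an optimal $S$ and keep the points $x$ for which $\sum_{y\in S}G(x-y)$ is at most twice its average over $S$. At least half of them are kept, and we let $\mu$ be uniform on these. If $x$ is the kept point nearest to $y$, then $|x-a|\leq2|y-a|$ for every kept $a$, and \eqref{potential} follows.

\subsection{From capacity to weights}
We use a ghost field, as in \cite{AiB}. Color each vertex green independently with probability $h$, and let $p_1=p_c+\e_0/(2\ell)$. For a deterministic set $\Lambda$, let $q_\Lambda(y)$ be the probability, in the model rooted at $y$, that some $p_1$-open path of positive length goes from $y$ to a green vertex and has all its vertices other than $y$ outside $\Lambda$.

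\begin{lemm}\label{escape}
Let $A\subset\Lambda$ be finite and non-empty. In the Poisson model, assume that $\Lambda$ contains the $p_1$-neighborhood of $A$. If $h\ell$ is small enough, then
\[\int_\Lambda\big(h+q_\Lambda(y)\big)\d y\geq c\min\Big(\frac{\capa(A)}{\ell\log\ell},\ h\ell^{d/2-\delta}\Big).\]
\end{lemm}
\begin{dem}
Run the invasion in a copy of the model rooted at $a\in A$. Call the index $i$ \emph{alive} if $w_1,\dots,w_i\leq p_1$ and none of $v_0,\dots,v_{i-1}$ is green. Let $M$ be the probability that $v_i$ is green for some alive $i$. It does not depend on $a$, and
\[M=h\sum_i\PP[i\text{ is alive}],\qquad M\geq\theta(p_1)\geq c/\ell\geq 2h.\]
On this event, consider the last vertex lying in $\Lambda$ on the path of the invasion tree from $a$ to the green vertex. Its index is alive. Either it is green, or the rest of the path is as in the definition of $q_\Lambda$. By Lemma \ref{fresh},
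\[M\leq\sum_i\EE\big[h+q_\Lambda(v_i)\,;\ i\text{ is alive},\ v_i\in\Lambda\big].\]

Alive vertices of depth at most $2\ell$ are joined to $a$ by a near-critical path, so their intensity at $y\neq a$ is at most $\sigma_{2\ell}(y-a)$. Any other alive vertex has at least $\ell$ alive ancestors at a distance in $[\ell,2\ell]$. By Lemmas \ref{fresh} and \ref{paths}(b), the intensity of these vertices is at most $\ell^{-1}(M/h)\sup\lambda_\ell\leq C(M/h)\ell^{-d/2+\delta}$. In the Poisson model $q_\Lambda(a)=0$, so the root contributes only $h$. In both models we get
\[M\leq h+C\int_\Lambda\Big((\log\ell)\,G(y-a)+\frac Mh\,\ell^{-d/2+\delta}\Big)\big(h+q_\Lambda(y)\big)\d y.\]
Now average over $a$ with the measure in \eqref{potential} and divide by $M$.
\end{dem}

We return to the invasion from $0$. Let $n\geq2$, $h=1/n$ and $p_1<p_2\leq p_c+\e_0$. Let $t$ be the first index in $[n,2n)$ with $w_{t+1}>p_2$, if there is one, and put $A=A_t$. On the lattice let $\Lambda=A$. In the Poisson model let
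\[U=U_t\cup\bigcup_{a\in A}B(a,p_2),\qquad\Lambda=\{y:\operatorname{dist}(y,U)\leq p_c\}.\]
Given $t$ and $v_0,\dots,v_t$, the other points form a Poisson process on $U^c$. Note that $U$ is a union of closed balls of radii at least $p_2$.

The next lemma says that the invasion rarely needs a heavy edge while it has many chances to escape by lighter ones. Related sprinkling arguments for finite supercritical clusters appear in \cite{Hu3}.

\begin{lemm}\label{insert}
For all $\xi>0$, $\ \PP\big[t\text{ exists},\ \int_\Lambda q_\Lambda\geq\xi\big]\leq Ce^{-c(p_2-p_1)\xi}$.
\end{lemm}
\begin{dem}
Put $\e=p_2-p_1$. A vertex is \emph{wet} if its $p_1$-open cluster contains a green vertex, and \emph{dry} otherwise. Let $E$ be the event that $t$ exists and $A$ has no green vertex. On $E$, the set $A$ is a union of $p_1$-open clusters and is dry. Given the weighted graph and the existence of $t$, the event $E$ has probability at least $(1-1/n)^{2n}\geq1/16$.

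\emph{Lattice model.} Let $W$ be the set of edges joining $A$ to a wet vertex outside $A$. Fix a finite set $Y$ of edges and resample their weights. With probability $\e^{|Y|}$ they all fall in $(p_1,p_2]$. Suppose that this happens, and that the original configuration was in $E\cap\{Y\subset W\}$. Then $Y$ can be read off from the new configuration. Indeed, the invasion restricted to dry vertices makes the same first $t$ steps and then finds no edge of weight at most $p_2$. This determines $t$ and $A$, and $Y$ is the set of edges leaving $A$ with weight at most $p_2$. Summing over $Y$ gives
\[\EE\big[(1+\e)^{|W|};E\big]\leq1.\]
Given $E$, $t$ and $A$, the mean of $|W|$ is at least $\sum_{y\in A}q_A(y)$. Jensen's inequality concludes the proof.

\emph{Poisson model.} Let $W$ be the set of $y\in U$ with $\operatorname{dist}(y,A)>p_1$ which lie within distance $p_1$ of a wet vertex. On $E$, add to $V$ a finite set $Y\subset W$. The points of $Y$ are wet and those of $A$ stay dry. As before, the invasion restricted to dry vertices determines $t$, $A$ and $U$, and $Y$ is the set of vertices in $U\setminus A$. A configuration thus arises in at most one way from this operation, and the Mecke formula gives
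\[\EE\big[e^{\Vol(W)};E\big]=\sum_{k\geq0}\frac1{k!}\,\EE\big[\Vol(W)^k;E\big]\leq1.\]
By Jensen's inequality, it suffices to show that, given $E$, $t$ and $v_0,\dots,v_t$,
\begin{equation}\label{shell}
\text{the mean of }\Vol\big(W\cap B(y,5p_c)\big)\text{ is at least }c\e\,q_\Lambda(y)\text{ for every }y\in\Lambda,
\end{equation}
and to integrate over $y$.

Tile space by cubes of diameter $p_c/10$. By the Harris--FKG inequality \cite{LP}, with probability at least $cq_\Lambda(y)$ the event defining $q_\Lambda(y)$ occurs and every cube which meets $B(y,5p_c)$ and misses $U$ contains a point. There is then a wet vertex $x$ with $|x-y|\leq p_1$ and $p_c<\operatorname{dist}(x,U)\leq3p_c$. Let $u$ be a point of $U$ nearest to $x$. Follow the cubes along the segment from $x$ towards $u$, stopping at distance $p_c/2$ from $u$. This yields a wet vertex $x'$ with $|x'-u|\leq0.6\,p_c$ and $\operatorname{dist}(x',U)\geq0.4\,p_c$.

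The set $U$ contains a ball $B(z,p_c/10)$ with $|z-u|\leq p_c/10$. Along a segment from $x'$ to a point of $B(z,p_c/20)$, the $1$-Lipschitz function $\operatorname{dist}(\cdot,U^c)$ goes from $0$ to at least $p_c/20\geq\e$. So it takes values in $(0,\e)$ on a subset of length at least $\e$. The points of this subset lie in $U\cap B(x',p_c)$, and their distance to $A$ exceeds $p_2-\e=p_1$. They belong to $W$. Integration in polar coordinates around $x'$ proves \eqref{shell}.
\end{dem}

\begin{lemm}\label{captolevel}
Let $0<2\alpha\leq\kappa\leq1$ and $(\kappa-\alpha)d/2\geq1+\alpha$. For small $\delta>0$, it is overwhelming that
\[\capa(A_n)<n^{\kappa-\delta}\qquad\text{or}\qquad\max_{n<i\leq2n}w_i\leq p_c+n^{-\alpha+4\delta}.\]
\end{lemm}
\begin{dem}
Take $\ell=n^{\kappa-\alpha}$ and $p_2=p_c+n^{-\alpha+4\delta}$. Then $h\ell\to0$ and $p_1\leq p_c+n^{-\alpha}$. If both alternatives fail, then $t$ exists and $\capa(A_t)\geq n^{\kappa-\delta}$. Lemma \ref{escape} gives $\int_\Lambda(h+q_\Lambda)\geq 2n^{\alpha-2\delta}$ for large $n$. By local regularity, $h\Vol(\Lambda)\leq n^\delta$ overwhelmingly. We conclude by Lemma \ref{insert} with $\xi=n^{\alpha-2\delta}$.
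\end{dem}

\subsection{From weights to capacity}
For $0<\beta\leq1/2$, let
\[J_n(\beta)=\big\{0\leq i\leq n:\ i\leq\sqrt n\ \text{ or }\ p_c<w_i\leq p_c+i^{-\beta}\big\}.\]
The event $\{i\in J_n(\beta)\}$ belongs to $\F_i$. An index of the second kind comes from an edge joining some earlier $v_j$ to $V\setminus A_j$, with weight in $(p_c,p_c+(j+1)^{-\beta}]$. By Lemma \ref{fresh},
\begin{equation}\label{J}
\EE|J_n(\beta)|\leq Cn^{1-\beta}.
\end{equation}

\begin{lemm}\label{leveltocap}
Let $0<\alpha\leq1/2$ and $\kappa\leq\min(1,\alpha(d-2)/2)$. Assume that, for every $\delta>0$, it is likely that $w_i\leq p_c+i^{-\alpha+\delta}$ for all $i\geq n$. Then, for every $\delta>0$, it is likely that $\capa(A_n)\geq n^{\kappa-\delta}$.
\end{lemm}
\begin{dem}
Let $\ell=n^{\alpha-2\delta}$. Let $S$ be the set of $x\in A_n$ of depth at least $2\ell$ such that the last $2\ell$ edges of the path from $0$ to $x$ are $p_c$-open. We call these edges the \emph{stem} of $x$.

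It is likely that $J_n(\alpha-\delta)$ contains every $i\leq n$ with $w_i>p_c$. In that case, each vertex of $A_n\setminus S$ descends from some $v_i$ with $i\in J_n(\alpha-\delta)$ by a $p_c$-open path of length less than $2\ell$. By \eqref{J} and Lemma \ref{paths}(a), the expected number of such descendants is at most $C\ell n^{1-\alpha+\delta}=Cn^{1-\delta}$. So it is likely that $|S|\geq n/2$. By Markov's inequality, the lemma will follow from
\begin{equation}\label{energy}
\EE\sum_{x,y\in S}G(x-y)\leq C\big(n+n^2\ell^{1-d/2+\delta}\big)\leq Cn^{2-\kappa+O(\delta)}.
\end{equation}

If the stems of $x$ and $y$ share a vertex, then $x$ and $y$ descend from their last common ancestor $v_i$ by two disjoint $p_c$-open paths. By Lemma \ref{fresh} and {\bf (T)}, these pairs contribute at most
\[Cn\Big(1+\int G^2+\iint G(x)G(y)G(x-y)\d x\d y\Big)\leq Cn,\]
because $d>6$.

If the stems are disjoint, there are at least $\ell^2$ pairs $(i,j)$ such that $x$ descends from $v_i$ and $y$ from $v_j$ by vertex-disjoint $p_c$-open paths with lengths in $[\ell,2\ell]$. By symmetry we may fix $i<j\leq n$. We retain only that the two paths lie in $V\setminus A_{i-1}$ and $V\setminus A_{j-1}$ respectively. Given $\F_j$, both connections are monotone events of the unexplored configuration, and they occur disjointly. Apply the diagram bound conditionally on $\F_j$. Whatever the positions of $x$ and $v_j$, the sum over $y$ produces a factor at most
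\[\sup_z\int\min(\sigma_{2\ell},\lambda_\ell)(y)\,G(y-z)\d y\leq C\ell^{2-d/2+\delta}.\]
Here we used Lemma \ref{paths}(b) for $|y-z|\leq\sqrt\ell$ and Lemma \ref{paths}(a) elsewhere. The remaining factor is the conditional mean of the number of vertices $x$ joined to $v_i$ in $V\setminus A_{i-1}$ by a $p_c$-open path of length at most $2\ell$. Its expectation is at most $C\ell$. Pairs with disjoint stems thus contribute at most $Cn^2\ell^{-2}\ell^{3-d/2+\delta}$, which proves \eqref{energy}.
\end{dem}

\subsection{Proof of Proposition \ref{level}}
By local regularity, it is overwhelming that $\sum_{y\in A_n}G(x-y)\leq n^{2/d+\delta}$ for all $x$. This gives $\capa(A_n)\geq n^{5/7-\delta}$. Apply Lemma \ref{captolevel} with $(\kappa,\alpha)=(5/7,1/3)$ on each dyadic block of indices. For every $\delta>0$, it is then overwhelming that $w_i\leq p_c+i^{-1/3+\delta}$ for all $i\geq n$. This proves the second claim.

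For the first one, alternate Lemmas \ref{leveltocap} and \ref{captolevel}:
\[\alpha=\tfrac13\ \Longrightarrow\ \kappa=\tfrac56\ \Longrightarrow\ \alpha=\tfrac5{12}\ \Longrightarrow\ \kappa=1\ \Longrightarrow\ \alpha=\tfrac12.\]
The numerical conditions of both lemmas hold at each step when $d=7$, hence for all $d\geq7$.\hfill$\square$

\section{Random walks on the trees}\label{sectree}
\subsection{Rays}
Let $t_\e$ be the last index $i$ with $w_i>p_c+\e$, or $0$ if there is none. It is finite by Proposition \ref{level}. Put $\pi_\e=v_{t_\e}$. All edges leaving $A_{t_\e-1}$ are heavier than $p_c+\e$, so every vertex invaded later descends from $\pi_\e$. It follows that $\pi_\e$ is the first vertex of the ray of $0$ from which this ray is $(p_c+\e)$-open. We define $\pi_\e(x)$ in the same way for any vertex $x$.

\begin{lemm}\label{depth}
For every $\delta>0$, it is likely that $d_T(0,x)\leq n^{1/2+\delta}$ and $|x|\leq n^{1/4+\delta}$ for all $x\in A_n$.
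\end{lemm}
\begin{dem}
It is likely that $w_i\leq p_c+i^{-1/2+\eta}$ for all $i\geq n^{1/4}$. Cut the path from $0$ to $x$ according to the indices of its edges. Those with index at most $2n^{1/4}$ have total Euclidean length at most $n^{1/4+\eta}$, by local regularity. For dyadic $m\in[n^{1/4},n]$, those with index in $(m,2m]$ form a descending $(p_c+m^{-1/2+\eta})$-open path. By Lemma \ref{tilt}, overwhelmingly all such paths have length at most $m^{1/2+2\eta}$. Each is then a union of at most $Cm^{3\eta}$ descending near-critical paths of length at most $\sqrt n$. By Lemmas \ref{fresh} and \ref{paths}(c), overwhelmingly none of these moves by more than $n^{1/4+\eta}$. Sum over $m$ and take $\eta$ small.
\end{dem}

\begin{lemm}\label{ray}
For every small $\delta>0$, the following events are likely as $\e\to0$:
\begin{enumerate}[\rm(i)]
\item $t_\e\leq\e^{-2-\delta}$, $\ d_T(0,\pi_\e)\leq\e^{-1-\delta}$ and $|\pi_\e|\leq\e^{-1/2-\delta}$;
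\item $d_T(\pi_{\e'},\pi_\e)\geq\e^{-1+2\delta}$, where $\e'=\e^{1-\delta}$.
\end{enumerate}
\end{lemm}
\begin{dem}
Part (i) follows from Proposition \ref{level} and Lemma \ref{depth}.

For (ii), let $\ell=\e^{-1+2\delta}$. Let $f$ be the probability that some infinite $(p_c+\e')$-open path starts at $0$ and is $(p_c+\e)$-open after its first $\ell$ edges. If such a path has an edge heavier than $p_c+\e$, cut it at the first one. The part before this edge is near-critical, and the part after it is again a path of the kind defining $f$. By the diagram bound and {\bf (P)},
\[f\leq C\e+C\ell\e'f.\]
Since $\ell\e'=\e^\delta$, we get $f\leq C\e$ for small $\e$.

Let $n=(\e')^{-2-\eta}$. By Proposition \ref{level}, it is likely that $t_{\e'}\in J_n(1/2-\eta)$. If this holds and (ii) fails, a path as above descends from some $v_i$ with $i\in J_n(1/2-\eta)$. By Lemma \ref{fresh} and \eqref{J}, this has probability at most $Cn^{1/2+\eta}\e$, which is $O(\e^{\delta/2})$ for small $\eta$.
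\end{dem}

We record a consequence of (ii), valid for small $\e$ because the ray is $(p_c+\e')$-open after $\pi_{\e'}$:
\begin{equation}\label{before}
\begin{array}{c}
\text{if $x$ lies on the ray, at or after $\pi_\e$, then the $\e^{-1+2\delta}$ edges}\\
\text{of the ray preceding $x$ exist and form a near-critical path.}
\end{array}
\end{equation}

\subsection{Basins}
The \emph{basin} of $0$ at scale $\e$ is
\[K_\e=\{y\in V:\pi_\e(y)=\pi_\e(0)\}.\]
It is a subtree of $T(0)$ which grows as $\e$ decreases. It is finite, as one sees by sending a unit mass from each $y$ to $\pi_\e(y)$. It contains the past of every vertex of the ray which comes strictly before $\pi_\e$. In particular, a path of $T(0)$ from $0$ to $K_\e^c$ must pass through $\pi_\e$.

\begin{prop}\label{basin}
Almost surely, $|K_\e|=\e^{-3+o(1)}$ as $\e\to0$. Moreover, for every $\delta>0$ there is $c>0$ such that, almost surely, for all small dyadic $\e$, all but $\e^{-3+c}$ of the vertices $y\in K_\e$ satisfy
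\[\e^{-1+\delta}\leq d_T(0,y)\leq\e^{-1-\delta}\qquad\text{and}\qquad\e^{-1/2+\delta}\leq|y|\leq\e^{-1/2-\delta}.\]
\end{prop}
\begin{dem}
By monotonicity we may assume that $\e$ is dyadic. Fix a small $\eta>0$ and let $\bar\e$ be the largest dyadic number not exceeding $\e^{1/d}$. Call a vertex \emph{typical} if its invasion satisfies the conclusions of Lemma \ref{ray}, with parameter $\eta$, at every dyadic scale at most $\bar\e$. It is likely that $0$ is typical. By mass transport, the expected proportion of atypical vertices in $K_\e$ equals the probability that $0$ is atypical. So there is $c(\eta)>0$ for which it is likely that
\begin{equation}\label{atyp}
K_\e\text{ contains at most }\e^{c(\eta)}|K_\e|\text{ atypical vertices.}
\end{equation}

\emph{Lower bound.} Let $Z$ be the set of vertices $z$ at which we can find, disjointly,
\begin{itemize}
\item an infinite $(p_c+\e)$-open path starting at $z$,
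\item an edge $\{z,z'\}$ with weight in $(p_c,p_c+\e^{1-\eta}]$,
\item a near-critical path of length at least $\e^{-1+2\eta}/2$ starting at $z'$.
\end{itemize}
If $0$ is typical, then $\pi_\e\in Z$ by Lemma \ref{ray}(ii) and \eqref{before}. By {\bf (P)}, Lemma \ref{paths}(d) and the diagram bound, $\PP[0\in Z]\leq C\e^{3-4\eta}$. Mass transport now gives
\[\PP\big[0\text{ is typical},\ |K_\e|\leq\e^{-3+5\eta}\big]\leq\e^{-3+5\eta}\,\PP[0\in Z]\leq C\e^\eta.\]

\emph{Upper bound.} For $R\in[1,\infty]$, let $N_R$ be the number of typical vertices in $K_\e\cap B(0,R)$ if $0$ is typical, and $N_R=0$ otherwise. We claim that
\begin{equation}\label{count}
\EE N_R\leq C\e^{-1}+C\e^{-O(\eta)}\min(R,\e^{-1/2})^6.
\end{equation}
The counted vertices which belong to $K_{\bar\e}$ lie in $B(0,2\bar\e^{\,-1/2-\eta})$, and they account for the first term. Any other one, say $y$, belongs to $K_{s/2}\setminus K_s$ for some dyadic $s\in(\e,\bar\e]$. In particular $|y|\leq Cs^{-1/2-\eta}$.

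Let $x$ be the first common vertex of the rays of $0$ and $y$. The ray of $x$ is $(p_c+s)$-open, since otherwise $\pi_s(y)=\pi_s(0)$. Also $x$ is not after $\pi_{s/2}$, so both invasions reach it within $n=(s/2)^{-2-\eta}$ steps. Put $\ell=s^{-1+2\eta}/2$ and write $(v'_j)$ for the invasion from $y$. By \eqref{before}, there are at least $\ell^2$ pairs $i,j<n$ such that $v_i$ and $v'_j$ precede $x$ on the two rays and are joined to it by near-critical paths with lengths in $[\ell,2\ell]$.

The sets $A_i$ and $A'_j$ span subtrees of the forest which do not contain $x$. So they lie in the two components of $T(0)\setminus\{x\}$ containing $0$ and $y$. It follows that the two paths and the ray of $x$ all avoid $A_{i-1}\cup A'_{j-1}$. By Lemmas \ref{fresh} and \ref{paths}, for a given point $y$ the probability of this situation is at most
\[\frac{n^2}{\ell^2}\,\big(\sup\lambda_\ell\big)\Big(\int\sigma_{2\ell}\Big)\theta(p_c+s)\leq Cs^{d/2-3-O(\eta)}.\]
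Integrating over $|y|\leq\min(R,Cs^{-1/2-\eta})$ gives at most $Cs^{-O(\eta)}\min(R,s^{-1/2})^6$. Summing over $s$ proves \eqref{count}. With $R=\infty$, \eqref{count} and \eqref{atyp} show that $|K_\e|\leq\e^{-3-O(\eta)}$ is likely. As $\eta$ is arbitrary, the first assertion is proved.

\emph{Distances.} By Lemma \ref{ray}, almost surely $d_T(0,\pi_\e)=\e^{-1+o(1)}$. The $d_T$-ball of radius $r$ around $0$ is therefore contained in a basin of scale $r^{-1+o(1)}$, so that
\begin{equation}\label{ball}
|\{y:d_T(0,y)\leq r\}|\leq r^{3+o(1)}.
\end{equation}
Let $\delta<1/4$, and take $\eta$ small in terms of $\delta$. The atypical vertices of $K_\e$ number at most $\e^{-3+c(\eta)+o(1)}$. The typical ones satisfy both upper bounds, by Lemma \ref{ray}(i). By \eqref{ball}, at most $\e^{-3+3\delta+o(1)}$ vertices violate the first lower bound. By \eqref{count} with $R=\e^{-1/2+\delta}$, it is likely that at most $\e^{-3+\delta}$ typical vertices violate the second one.
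\end{dem}

\subsection{Proof of parts (1) and (2) of Theorem \ref{general}}\label{conclusion}
Proposition \ref{basin} and \eqref{ball} show that the ball of radius $r$ has $r^{3+o(1)}$ vertices.

Let $H$ be any enlargement of $T(0)$. We check Criterion \ref{crit} with $a=3$ and $D_r=K_{1/r}$. For large $r$, the set $D_r$ is a subtree with at most $r^4$ vertices. By local regularity it lies in $B(0,r^5)$, where the degrees of $H$ are $r^{o(1)}$. Condition (1) follows. So does condition (4), for $f=d_T(0,\cdot)$ with $b=1$ and for $f=|\cdot|$ with $b=1/2$. Condition (3) holds because $\Reff\leq Cd_T$. It only remains to check condition (2). For $H=T(0)$, it follows from
\[\Reff(0,D_r^c)\geq c\,d_T(0,\pi_{1/r})=r^{1+o(1)}.\]
This proves part (1).

For the invasion tree, take $a=2$ and $D_r=A_{t_{1/r}}$. All other vertices of $I(0)$ descend from $\pi_{1/r}$, so Lemma \ref{ray} gives conditions (1) and (2). Lemma \ref{depth} gives condition (3). This proves part (2).\hfill$\square$

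\section{Random walks on enlargements}\label{secenl}
We now assume that $d\geq300$. By Subsection \ref{conclusion}, part (3) of Theorem \ref{general} reduces to the bound
\begin{equation}\label{resist}
\Reff(0,K_\e^c)\geq\e^{-1+o(1)}
\end{equation}
in any enlargement. We shall show that most vertices of a long stretch of the ray are bypassed only by edges whose endpoints are close to each other in the tree.

\subsection{Long bypasses are rare}
Fix $\delta>0$, and then $\eta>0$ small in terms of $\delta$. Put
\[s=\e^{-\delta},\qquad\e'=\e^{1-\eta},\qquad\ell=(\e')^{-1+2\eta}.\]
A vertex is \emph{tame} if its invasion satisfies $w_i\leq p_c+i^{-3/10}$ for all $i\geq s/8$. A vertex $u$ is \emph{bypassed} if:
\begin{itemize}
\item its ray is $(p_c+\e')$-open;
\item its past contains a near-critical path of the forest, of length $\ell$, ending at $u$;
\item there are tame vertices $y,y'\in T(u)$, exactly one of which is in the past of $u$, with $|y-y'|\leq\e^{-\eta}$ and $d_T(y,y')\geq s$.
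\end{itemize}

\begin{lemm}\label{bypass}
$\PP[0\text{ is bypassed}]\leq C\e^{2+\delta-O(\eta)}$.
\end{lemm}
\begin{dem}
Let $x$ be the first common vertex of the rays of $y$ and $y'$. The vertex $u$ lies on the path $\gamma$ of the forest from $y$ to $y'$, and $x$ comes strictly after $u$ on the ray of $u$. Name the two points so that $d_T(y,x)\geq d_T(y',x)$. By mass transport, we may put $y$ at the origin and count the pairs $(y',u)$. Fix the point $y'$ and a dyadic $L\geq s/4$, and suppose that $L\leq d_T(0,x)<2L$. There are at most $4L$ choices for $u$. Let $Q_L$ be the probability that at least one of them is possible.

Put $n=L^4$ and $m=L^{1/4}$. On the path from $0$ to $x$, let $v_i$ be the last vertex with $i\leq n$ and $d_T(v_i,x)\geq m$. If $d_T(v_i,x)=m$, the edges between $v_i$ and $x$ have indices at least $L/2$. Otherwise their indices exceed $n$, and there are fewer than $2L$ of them. In both cases, tameness shows that they form a near-critical path when $\e$ is small. Similarly, let $v'_j$ be the last vertex of the path from $y'$ to $x$ whose index $j$ in the invasion from $y'$ is at most $n$. The path from $v'_j$ to $x$, possibly of length zero, is near-critical. As in the proof of Proposition \ref{basin}, these two paths and the ray of $x$ avoid $A_{i-1}\cup A'_{j-1}$. Summing over $i$ and $j$, Lemmas \ref{fresh} and \ref{paths} give
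\begin{equation}\label{Q1}
Q_L\leq Cn^2\,m^{2-d/2}\,L\leq CL^{-28}.
\end{equation}

For $L<\e^{-1/10}$ we also use the first two properties of $u$. The ray of $x$ is $(p_c+\e')$-open, which gives a factor $C\e'$. The path of length $\ell$ in the past of $u$, read from $u$, follows $\gamma$ for at most $2L$ steps and then leaves it for good at some vertex $u'$. It does not meet the ray of $x$. Since $A_i$ and $A'_j$ are subtrees which meet $\gamma$, the part beyond $u'$ meets $A_i\cup A'_j$ at most in an initial segment, of length at most $n$. As $n+2L=o(\ell)$, there remains a near-critical path of length at least $\ell/2$ which avoids $A_i\cup A'_j$ and has no edge or interior vertex in common with the other paths. By Lemma \ref{paths}(d), it gives a factor $C\ell^{-1+\eta}$.

We still have to sum over its starting point. If $u'\in A_i\cup A'_j$, we start it at its first vertex outside this set. That vertex is within bounded distance of the set, which costs a factor $Cn$. Otherwise we start it at $u'$, which lies between $v_i$ and $v'_j$ on $\gamma$. This part of $\gamma$ is then cut by $x$ and $u'$ into three near-critical pieces, one of which has length at least $m/2$. We bound the kernel of that piece by its supremum and integrate the other two, which costs one more factor $CL$. Altogether,
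\begin{equation}\label{Q2}
Q_L\leq Cn^2\,m^{2-d/2}\,L\,(n+L)\,\e'\ell^{-1+\eta}\leq CL^{-24}\e^{2-O(\eta)}.
\end{equation}

Using \eqref{Q1} for $L\geq\e^{-1/10}$ and \eqref{Q2} otherwise, we get $4LQ_L\leq CL^{-1}\e^{2-O(\eta)}$. It remains to sum over $L\geq s/4$ and to integrate over $|y'|\leq\e^{-\eta}$.
\end{dem}

\subsection{Proof of part (3) of Theorem \ref{general}}
Let $\Gamma$ be the set of vertices of the ray of $0$ from $\pi_{\e'}$, included, to $\pi_\e$, excluded. Almost surely, the following holds for all small dyadic $\e$.
\begin{itemize}
\item We have $|\Gamma|\geq\e^{-1+2\eta}$, and every $u\in\Gamma$ has the first two properties of a bypassed vertex. This follows from Lemma \ref{ray}(ii) at scale $\e$ and from \eqref{before} at scale $\e'$.
\item The past of every $u\in\Gamma$ is contained in $K_\e$. So it has at most $\e^{-3-\eta}$ vertices and lies in $B(0,\e^{-5})$.
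\item All vertices of $B(0,\e^{-6})$ are tame, by Proposition \ref{level}.
\item At most half of the vertices of $\Gamma$ are bypassed. Indeed, by mass transport and Lemma \ref{bypass}, the expected number of bypassed vertices on the ray of $0$ whose past has at most $\e^{-3-\eta}$ vertices is at most $C\e^{-1+\delta-O(\eta)}$.
\end{itemize}

Let $H$ be an enlargement of $T(0)$, and let $u\in\Gamma$ not be bypassed. The set $\Pi_u$ of edges of $H$ leaving the past of $u$ separates $0$ from $K_\e^c$. For small $\e$, these edges have Euclidean length at most $\e^{-\eta}$ and tame endpoints. The endpoints of each are therefore at $d_T$-distance less than $s$ from one another, and hence from $u$. By local regularity, $|\Pi_u|\leq\e^{-O(\delta)}$.

For two such vertices with $d_T(u,u')>s$, the sets $\Pi_u$ and $\Pi_{u'}$ are disjoint. We thus have at least $c\e^{-1+2\eta}/s$ disjoint cutsets. The Nash-Williams inequality \cite[\S2.5]{LyP} gives $\Reff(0,K_\e^c)\geq\e^{-1+O(\delta)}$. Since $\delta$ is arbitrary, \eqref{resist} follows.\hfill$\square$

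\section{Examples}\label{examples}
We check the assumptions for the models of Theorem \ref{main}, which completes its proof.

\subsection{Poisson point processes}
After a dilation, the $p$-open graph is the random connection model with connection function $\varphi=\mathbf 1_{B(0,1)}$ and intensity $\nu=p^d$. Thus $|\nu-\nu_c|$ is comparable to $|p-p_c|$ near the critical point. Write $\tau$ for the two-point function at intensity $\nu$, and $\chi=1+\nu\int\tau$. The following facts hold for all sufficiently large $d$.

Dickson and Liu \cite{DL} proved that, at $\nu_c$, the function $\tau(x)$ is asymptotic to a constant multiple of $|x|^{2-d}$. This gives {\bf (T)}. Heydenreich, van der Hofstad, Last and Matzke \cite{HHLM} proved that the triangle diagram is small and that $\chi\leq C/(\nu_c-\nu)$. Caicedo and Dickson \cite{CD} deduced from the triangle condition that the percolation probability is comparable to $\nu-\nu_c$ just above $\nu_c$. This is {\bf (P)}.

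It remains to bound the second moment in {\bf (S)}. For $\nu_c/2\leq\nu<\nu_c$, the lace expansion of \cite[Section 5]{HHLM} gives, in Fourier variables,
\[1+\nu\hat\tau(k)=\frac1{1-\nu\hat J(k)},\qquad J=\varphi+\Pi,\]
where $|\hat\Pi(0)-\hat\Pi(k)|\leq C(\hat\varphi(0)-\hat\varphi(k))$ uniformly in $\nu$. Hence
\[\int\big(1-\cos(k\cdot x)\big)\tau(x)\d x=\big(\hat J(0)-\hat J(k)\big)\,\chi\,\big(1+\nu\hat\tau(k)\big)\leq C|k|^2\chi^2.\]
Letting $k\to0$ along the coordinate axes, Fatou's lemma gives $\int|x|^2\tau(x)\d x\leq C\chi^2$. This proves {\bf (S)}. Part (1) of Theorem \ref{main} follows, with $d_0\geq300$.

\subsection{Lattices}
The critical two-point function is comparable to $G$ on sufficiently spread-out lattices with $d\geq7$ \cite{HHS}, and on the nearest-neighbor lattice with $d\geq11$ \cite{Ha,FH}. This gives {\bf (T)} and the triangle condition, which implies {\bf (P)} by \cite{AiB,BA}. For the same models, Hutchcroft, Michta and Slade \cite{HMS} proved that
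\[\tau_{p_c-\e}(x)\leq CG(x)\,e^{-c\sqrt\e\,|x|}.\]
Summing over $x$ gives {\bf (S)}, and part (2) of Theorem \ref{main} follows.

\end{document}
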